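\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Fr}{\op{Fr}}
\newcommand{\supp}{\op{supp}}
\newcommand{\ram}{\op{ram}}

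\begin{document}

\title[Hilbert's tenth problem over multiple $\Z_p$-extensions]
{Hilbert's tenth problem over multiple $\Z_p$-extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert's tenth problem, infinite algebraic extensions, Iwasawa theory,
Selmer groups, congruences}
\subjclass[2020]{11U05, 11R23, 11G10}

\begin{abstract}
Let $p$ be an odd prime and let $L$ be a $\Z_p^d$-extension of an arbitrary number
field, with $d\geq 2$. We prove that no algorithm decides whether a system of
polynomial equations with integer coefficients has a solution in the field $L$.
This applies, for instance, to the $\Z_p^2$-extension of an imaginary quadratic
field. Along the way we construct an abelian variety whose group of $L$-points is
infinite and finitely generated. Both results rely on the recently announced
finiteness of Tate--Shafarevich groups.
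\end{abstract}

\maketitle

\section{Introduction}

Hilbert's tenth problem over a ring $R$ asks for an algorithm which decides whether
a given system of polynomial equations with integer coefficients has a solution in
$R$. For $R=\Z$ there is none, by the work of Davis, Putnam, Robinson and
Matiyasevich \cite{Ma}. The answer is now also known to be negative for the
following rings of algebraic numbers:
\begin{itemize}
\item the ring of integers of any number field (Koymans--Pagano \cite{KP},
Alp\"oge--Bhargava--Ho--Shnidman \cite{ABHS});
\item the rings of integers of some infinite extensions of $\Q$, among them the
finitely ramified abelian ones (Shlapentokh \cite{Sh}, Mazur--Rubin--Shlapentokh
\cite{MRS});
\item the field $\Q$ (OpenAI \cite{OA1}; see also \cite{BB1}), and all number fields
(Bhargava--Burungale \cite{BB2}, using $abc$ when the field is not totally real).
\end{itemize}

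This leaves the \emph{fields} of infinite degree over $\Q$, for which there is no
uniform answer. The field $\bar\Q$ is decidable, and so is the field of totally real
numbers \cite{FHV}. A counting argument gives undecidable fields, but says nothing
about any explicitly given one. The proofs for number fields rest on a height
inequality over a fixed field and on an elliptic curve of minimal positive rank.
Neither is at hand when the unknowns may have arbitrarily large degree. In this paper
we solve the problem for the multiple $\Z_p$-extensions of Iwasawa theory, with $p$
odd.

We use the following result as a black box.

\begin{theorem}[OpenAI \cite{OA2}]\label{sha}
The Tate--Shafarevich group of an abelian variety over a number field is finite.
\end{theorem}

This comes from a recent preprint, which we cite through \cite{Ge} and whose proof we
have not checked. A reader who prefers not to rely on it should read our results as
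consequences of the Tate--Shafarevich conjecture. No other unpublished result enters
the proofs. In particular, we use neither $abc$ nor the undecidability of Hilbert's
tenth problem over $\Q$.

\subsection{Main results}
Throughout, $p$ is an odd prime. A \emph{$\Z_p^d$-extension} is a Galois extension
with group $\Z_p^d$, and its \emph{layers} are its finite subextensions.

\begin{theorem}\label{main}
Let $K$ be a number field and let $L/K$ be a $\Z_p^d$-extension with $d\geq 2$. There
is an algorithm which attaches to each Turing machine a system of polynomial
equations over $\Z$ that is solvable in $L$ if and only if the machine halts. Hence
Hilbert's tenth problem has a negative answer over the field $L$.
\end{theorem}

There is no hypothesis on $K$, on the splitting of $p$, or on Iwasawa invariants.

\begin{corollary}\label{examples}
Hilbert's tenth problem has a negative answer over
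\begin{enumerate}
\item the compositum of all $\Z_p$-extensions of a number field which is not totally
real;
\item the field $K(E[p^\infty])$, where $E$ is an elliptic curve with complex
multiplication over a number field $K$.
\end{enumerate}
\end{corollary}

The first half of the proof is a statement about Mordell--Weil groups. Ranks in the
individual $\Z_p$-extensions inside a $\Z_p^2$-extension have been studied with
Hilbert's tenth problem in view (cf.\ \cite{Lim}). We need to control the whole tower
at once.

\begin{theorem}\label{MW}
Let $K$ be a number field and let $L/K$ be a $\Z_p^d$-extension with $d\geq 1$. There
is an abelian variety $B$ over $K$ such that $B(L)$ is infinite and finitely
generated.
\end{theorem}

\subsection{Method of proof}
Put $G=\op{Gal}(L/K)$. For Theorem \ref{MW} we pass through a chain of congruent
twists of one abelian variety, each congruence being deeper than the one before. A
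congruence preserves the bounds on Selmer groups obtained so far, up to local terms at
the new bad primes. This principle goes back to Greenberg and Vatsal \cite{GV}, and
Ray and Weston \cite{RW} apply it to bound ranks in anticyclotomic towers. We choose
each twist so that it also lowers the dimension of the set of characters of $G$ at
which no bound is known. The choice is governed by a pairing of the kind introduced by
Mazur and Tate \cite{MT}. A parity argument keeps the rank positive.

For Theorem \ref{main} we do not define $\Z$ in $L$. Instead we run a Turing machine
on the group $G$. There are three steps.
\begin{enumerate}
\item We give a diophantine test for a Galois cohomology class to be unramified. It
plays the part of the conditions excluding poles of odd order in \cite{OA1,BB2}, but
it has to work in all layers at once. The test asks for points on genus one curves
over dihedral extensions (compare \cite{CW}). We find them by shrinking Selmer groups,
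following Swinnerton-Dyer \cite{SD} and Mazur--Rubin \cite{MR2}.
\item Theorem \ref{MW} lets us name $G$-stable sets of primes. The reciprocity law
can then be applied to one class and \emph{every} conjugate of another. In this way we
define the invariants of suitable subgroups of $G$ in $\cO_L/\lambda\cO_L$, for an
auxiliary prime $\lambda$ of $K$.
\item Three such rings of invariants suffice to express periodic tilings of the plane.
\end{enumerate}

\subsection{Outlook}
Our method does not treat $d=1$, since the last step needs two independent directions
in $G$. It does not treat $p=2$, since the second step needs $-1$ to be a power of an
auxiliary prime modulo every power of $p$. We also leave open whether $\Z$ is
diophantine in the fields of Theorem \ref{main}.

\subsection{Organization}
Section \ref{s2} collects background. Theorem \ref{MW} is proved in Section \ref{s3}.
Section \ref{s4} contains the ramification test and its combination with reciprocity.
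Theorem \ref{main} is proved in Section \ref{s5}, and Corollary \ref{examples} in
Section \ref{s6}.

\section{Preliminaries}\label{s2}

\subsection{Diophantine sets}
Let $L_0/K_0$ be the extension for which Theorem \ref{main} is to be proved. Let $M$
be a finite extension of $L_0$. We call a subset of $M^n$ \emph{diophantine} if, in
coordinates for a basis of $M/L_0$, it is a projection of the set of $L_0$-solutions
of a system of polynomial equations over $L_0$. Finite unions and intersections of such
sets are diophantine, and so is $M^\times$. With this convention we may enlarge the
base field without losing any set already constructed.

\begin{lemma}\label{constants}
Let $k\subset L_0$ be a number field. A system of equations over $k$ can be converted
effectively into a system over $\Z$, in such a way that one is solvable in $L_0$ if and
only if the other is.
\end{lemma}

\begin{proof}
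There are finitely many embeddings $k\to L_0$. By K\"onig's lemma there is a number
field $k'=\Q(\theta)$, with $k\subset k'\subset L_0$, such that every embedding
$k\to L_0$ which extends to $k'$ extends to $L_0$. An embedding of $L_0$ in itself is
an automorphism. Write the coefficients as polynomials in $\theta$, replace $\theta$ by
an unknown satisfying its minimal polynomial, and clear denominators. An automorphism
of $L_0$ carries any solution of the new system to a solution of the old one.
\end{proof}

\begin{lemma}\label{integrality}
Let $K$ be a totally imaginary finite extension of $K_0$, let $L=L_0K$, and let $v$ be
a prime of $K$. The ring $\cO_{L,v}$ of elements integral at all primes above $v$ is
diophantine. So is the condition that a monic separable polynomial of given degree has
a root in every completion above $v$ of some layer.
\end{lemma}

\begin{proof}
Take a quaternion algebra over $K$ ramified exactly at $v$ and another prime $v'$.
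Local degrees in $L/K$ are odd, so over each layer it ramifies exactly above $v$ and
$v'$. By Park's extension \cite[Proposition 2.3]{Pa} of a result of Poonen, the sums of
two reduced traces of elements of reduced norm one form the ring
$\cO_{L,v}\cap\cO_{L,v'}$. The sum of these rings for two choices of $v'$ is
$\cO_{L,v}$.

For the second claim, rescale the polynomial $g$ to have coefficients in $\cO_{L,v}$,
and let $\pi_v\in K$ be a uniformizer. By Hensel's lemma and weak approximation, the
condition says that $g(x)\in\pi_v\,g'(x)^2\cO_{L,v}$ for some $x\in\cO_{L,v}$.
\end{proof}

\subsection{Characters of $\Z_p^d$}
Let $\hat G$ be the group of finite order characters $G\to\bar\Q_p^\times$ of
$G\simeq\Z_p^d$. A \emph{flat} of dimension $j$ is a coset $\chi_0\hat H$, where
$H\simeq\Z_p^j$ is a quotient of $G$. Let $\cO$ be the ring of integers of a finite
extension of $\Q_p$, with uniformizer $\varpi$, and normalize $v_p(p)=1$. The next
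lemma is essentially due to Monsky \cite{Mo}.

\begin{lemma}\label{monsky}
Let $H\simeq\Z_p^j$ with $j\geq1$, let $f\in\cO[[H]]$ be prime to $\varpi$, and let
$\kappa>0$. Then $v_p(\chi(f))<\kappa$ for all $\chi\in\hat H$ outside a finite union
of flats of dimension less than $j$.
\end{lemma}

\begin{proof}
If not, some ultrafilter on $\hat H$ contains $\{\chi:v_p(\chi(f))\geq\kappa\}$ and
contains no proper flat. Take limits along it. For $h\neq1$, the order of $\chi(h)$
tends to infinity.

Write $\chi=\zeta_\chi^{a_\chi}$ with $a_\chi:H\to\Z_p$ surjective, and put
$a=\lim a_\chi$. Choose $\gamma_1$ with $a(\gamma_1)=1$, and repeat the construction in
$\ker a$. We obtain a basis $\gamma_1,\dots,\gamma_j$ for which the numbers
$t_i=v_p(\chi(\gamma_i)-1)$ and the ratios $t_i/t_{i+1}$ all tend to $0$.

Expand $f$ in the $\gamma_i-1$. Among the monomials with unit coefficient, only
finitely many are minimal under divisibility. So the lexicographically least one,
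comparing exponents of $\gamma_j-1$ first, eventually has smaller valuation than every
other term. Thus $v_p(\chi(f))\to0$, a contradiction.
\end{proof}

\subsection{Parity and congruences}
The next theorem combines \cite[Theorem 1.4]{MR1} with the main result of \cite{Ne2}.
We write $h^1_f$ for the dimension of the rational Bloch--Kato Selmer group and $w_v$
for the local root number.

\begin{theorem}[Mazur--Rubin, Nekov\'a\v r]\label{parity}
Let $t$ be an odd prime and $K$ a number field. Let $T_1,T_2$ be $G_K$-stable lattices
in direct summands of Artin twists of $t$-adic Tate modules, each with a perfect
alternating pairing with cyclotomic multiplier. Suppose that their reductions are
isometric, by a $G_K$-isomorphism which lifts to a $G_{K_v}$-isomorphism
$T_1\simeq T_2$ for every $v\mid t$. Then
\[(-1)^{h^1_f(T_1)-h^1_f(T_2)}=\prod_{v\nmid t\infty}w_v(T_1)/w_v(T_2).\]
\end{theorem}

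\section{Iwasawa theory of congruent twists}\label{s3}

In proving Theorem \ref{MW} we may replace $K$ by a finite extension $K'$ and $L$ by
$LK'$. Indeed, $L\otimes_KK'$ is a product of copies of $LK'$, so Weil restriction
brings us back to $K$.

\subsection{The initial abelian variety}
Fix a totally real field $\mathsf F\subset\bar\Q$ with a prime $\p\mid p$ of residue
degree $2$, whose ramification index $e$ is prime to $p$ and exceeds $3p^d$. Embed
$\bar\Q$ in $\bar\Q_p$ so as to induce $\p$. Let $\varpi_0$ be a uniformizer at $\p$,
and put $\kappa=v_p(\varpi_0)=1/e$. Then $\kappa\neq v_p(\zeta-1)$ for every root of
unity $\zeta$. The group $\Gamma=\op{SL}_2(\cO_{\mathsf F}/\p^2)$ is perfect.

\begin{lemma}\label{baseA}
After enlarging $K$, we have $\mu_{4p}\subset K$, and there is an abelian variety $A/K$
of dimension $[\mathsf F:\Q]$ with multiplication by $\cO_{\mathsf F}$ such that
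\begin{enumerate}
\item $A$ has good ordinary reduction above $p$;
\item the image of $G_K$ in $\op{Aut}A[\p^2]$ is $\Gamma$;
\item at some prime $\n\nmid p$, the reduction is split toric and $A[\p]$ is ramified;
\item $N\n\equiv-1\pmod{\ell_0}$ for some odd prime $\ell_0\nmid\#\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $K$ so that it contains $\mu_{4p}$ and carries an elliptic curve with rational
$4$-torsion and good ordinary reduction above $p$. Choose $\ell_0$ unramified in $K$,
and then $\n$ satisfying (4). Let $Y/K$ be a geometrically connected Hilbert modular
variety of full level $4$ containing the points $E\otimes\cO_{\mathsf F}$, for elliptic
curves $E$.

The local points satisfying (1) form non-empty open sets. So do those satisfying (3),
as one sees from a Tate curve whose parameter is the fourth power of a uniformizer. The
arithmetic and geometric monodromy groups of the $\p^2$-torsion over $Y$ both equal
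$\Gamma$. By the Chebotarev theorem over finite fields, each conjugacy class of $\Gamma$
is the Frobenius class on a non-empty open subset of $Y(K_v)$, for some further prime
$v$.

Moret-Bailly's theorem \cite{MB} gives a point of $Y$, over an extension in which all
these primes split completely, which lies in all these open sets. Its Galois image
meets every conjugacy class of $\Gamma$, and therefore equals $\Gamma$.
\end{proof}

Choose a quadratic extension $K'/K$ in which $\n$ is inert, while the other bad primes
and the primes above $p\ell_0$ split. Fix $c\in G_K\setminus G_{K'}$. It acts trivially
on $G=\op{Gal}(LK'/K')$. A character $\psi$ of $G_{K'}$ of odd order is
\emph{dihedral} if $\psi^c=\psi^{-1}$. For any finite order character $\psi$, put
\[r(\psi)=\dim_{\bar\Q}\bigl(A(\bar K)\otimes_{\cO_{\mathsf F}}\bar\Q(\psi)\bigr)^{G_{K'}}.\]

\begin{lemma}\label{psi0}
There are a dihedral character $\psi_0$ of order $\ell_0$ and a finite $c$-stable set
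$S_0$ of primes of $K'$ with the following properties.
\begin{enumerate}
\item $S_0$ contains the primes above $p$ and those where $A$ or $\psi_0$ ramifies, and
the $S_0$-class group of $K'$ is trivial.
\item $\psi_0$ is locally non-trivial at every $v\in S_0\setminus\{\n\}$.
\item $r(\psi_0\psi')$ is odd for every dihedral $\psi'$ of $p$-power order which is
locally trivial on $S_0$ and ramified only at primes split in $K'/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the bad primes, the primes above $p\ell_0$, and enough conjugate pairs of
split primes to generate the class group. By global duality and Chebotarev's theorem,
there is a character $\phi$ of order $\ell_0$ with prescribed local components on this
set, whose remaining ramification is at split primes. Prescribe a non-trivial unramified
character at one prime of each pair, and the trivial character at the other. At $\n$
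prescribe either the trivial character or a ramified character of
$K_\n'^\times/K_\n^\times$. The latter exists because $\ell_0\mid N\n+1$. This gives two
candidates $\phi/\phi^c$ for $\psi_0$.

Apply Theorem \ref{parity} with $t=\ell_0$ to the twists by $\op{Ind}\psi_0$ of a rank
two Tate module of $A$. By Theorem \ref{sha} we have $h^1_f=r(\psi_0)$. At a split prime
the local root number is $1$, since the representation is the sum of two dual pieces
with determinant trivial on $-1$. At a non-split prime, an unramified dihedral character
is locally trivial. At $\n$, the root number of the twist by $\rho=\op{Ind}\psi_0$ is
$\det\rho(-1)\cdot(-1)^{\langle\rho,1\rangle}$, and it differs for the two candidates.
So one candidate has $r(\psi_0)$ odd. Add its ramified primes to the set. Part (3)
follows from the same computation with $t=p$.
\end{proof}

\subsection{Selmer complexes}
Put $T=T_\p A\otimes_{\cO_{\mathsf F,\p}}\cO$, where $\cO$ is enlarged as needed. For
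$v\mid p$, let $T^+\subset T$ be the line given by the formal group.

Call a prime $v\notin S_0$ of $K'$ \emph{auxiliary} if it is split over $K$, if
$\psi_0(\Fr_v)=1$, and if $\Fr_v$ acts on $A[\p^2]$ as $1+\varpi_0Y$ with $Y$
invertible. For such a prime and any $p$-power root of unity $\zeta$,
\begin{equation}\label{euler}
\varpi_0\ \text{ kills }\ T/(\zeta\,Nv^{-1}\Fr_v-1)T.
\end{equation}
Indeed, the operator is $(\zeta-1)+\zeta\varpi_0Y$ modulo $\varpi_0^2$, and
$v_p(\zeta-1)\neq\kappa$. This uniform bound is the reason for working with $\mathsf F$.

Let $S=S_0\cup Q$, where $Q$ is a finite $c$-stable set of auxiliary primes, and write
$G_S$ for $G_{K',S}$. Let $\Lambda$ be $\cO$ or $\cO[[H]]$. Let
$\Psi:G_S\to\Lambda^\times$ be the product of $\psi_0$ and a residually trivial
character unramified at $\n$, and put $\bT=T\otimes\Psi$. We use the following local
conditions $U_v$, given as complexes of continuous cochains:
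\begin{itemize}
\item $C^\bullet(K'_v,T^+\otimes\Psi)$ for $v\mid p$;
\item the unramified cochains with values in $\bT^{I_\n}$ for $v=\n$;
\item all of $C^\bullet(K'_v,\bT)$ for the other $v\in S$.
\end{itemize}
The Selmer complex \cite[Chapter 6]{Ne1} is
\[C_S(\Psi)=\op{Cone}\Bigl(C^\bullet(G_S,\bT)\oplus\bigoplus_{v\in S}U_v\longrightarrow
\bigoplus_{v\in S}C^\bullet(K'_v,\bT)\Bigr)[-1].\]
It is perfect and commutes with derived base change. At $\n$ this uses that $A[\p]$ is
ramified. The residual representation is irreducible, so residually there is no
cohomology in degrees $0$ and $3$. The Euler characteristic is $0$. Hence $C_S(\Psi)$ is
represented by a square matrix in degrees $1$ and $2$, and its cokernel
$X_S(\Psi)=H^2(C_S(\Psi))$ commutes with base change.

At $v\in S_0\setminus\{\n\}$, some element of the decomposition group acts on the
residual representation as a scalar of order $\ell_0$. So the local $H^0$ and $H^2$ of
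all residual subquotients vanish at these primes.

For $\Psi$ of finite order, let $\op{ex}_S(\Psi)\in[0,\infty]$ be the valuation of the
annihilator of $X_S(\Psi)$. Kummer classes satisfy the local conditions after inverting
$p$. Therefore
\begin{equation}\label{rankzero}
\op{ex}_S(\Psi)<\infty\quad\Longrightarrow\quad r(\Psi)=0.
\end{equation}

\subsection{Choosing a twist}

\begin{proposition}\label{step}
Let $\psi$ be the product of $\psi_0$ and a character of $G_S$ of $p$-power order
unramified at $\n$. Let $k\geq1$, let $\zeta$ be a root of unity of order $p^k$, and put
$\pi=\zeta-1$. Suppose given finitely many flats of positive dimension in $\hat G$.

Then there are a finite $c$-stable set $Q'$ of auxiliary primes outside $S$ and a
dihedral character $\psi':G_{S\cup Q'}\to\mu_{p^k}$, locally trivial on $S$, such that
on each given flat
\[\op{ex}_{S\cup Q'}(\psi\psi'\chi)\leq v_p(\pi)+2\kappa\]
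for all $\chi$ outside a finite union of flats of smaller dimension.
\end{proposition}

\begin{proof}
Consider one flat $\chi_0\hat H$. Put $\Lambda=\cO[[H]]$ and
$\Psi=\psi\chi_0\langle\cdot\rangle$, where $\langle\cdot\rangle$ is the tautological
character. Let $D=\Lambda_{(\varpi)}$, a discrete valuation ring. Its residue field
$\cK$ is the fraction field of $\Omega=\Lambda/\varpi$. Put $W=\bT/\varpi$ and
$W^*=\op{Hom}(W,\Omega(1))$. By Lemma \ref{monsky}, it suffices to arrange that
$\pi\varpi_0$ kills $X_{S\cup Q'}(\Psi\psi')\otimes D$ for each flat.

\emph{Step 1: reduction to a bilinear form.}
Suppose that $Q'$ and $\psi'$ are given, and that each $\q\in Q'$ has non-trivial
Frobenius $\gamma_\q\in H$. Then the local cohomology at $Q'$ vanishes over $D$.

Let $C$ and $C'$ be the Selmer complexes of $\Psi$ and $\Psi\psi'$ for $S\cup Q'$,
tensored with $D$, with one change: for $v\in Q$ replace $U_v\otimes D$ by its truncation
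in degrees $\leq1$. This replaces $H^2$ by a submodule. The quotient lies in
$\bigoplus_{v\in Q}H^2(K'_v,\bT)\otimes D$, which is killed by $\varpi_0$: a summand is
zero unless $\Fr_v$ is trivial in $H$, and then \eqref{euler} applies. So we need $\pi$
to kill $H^2(C')$.

Both complexes are represented by square matrices over $D$, and $C$ is independent of
$Q'$ up to inflation. No local condition now has an $H^2$. Modulo $\varpi$, the cones of
the maps from the local conditions to the local cochains have no $H^0$. Hence we have
\begin{equation}\label{injsurj}
H^1(C/\varpi)\hookrightarrow H^1(G_S,W)\otimes\cK,\qquad
H^2_c(G_S,W)\otimes\cK\twoheadrightarrow H^2(C/\varpi).
\end{equation}

Write $\psi'\equiv1+\pi h\pmod{\pi\varpi}$, where $h$ is a homomorphism to $\F_p$. The
complexes $C$ and $C'$ have the same terms. Modulo $\pi\varpi$, their differentials
differ by $\pi h\,\cup$ on the global cochains. So $C/\pi=C'/\pi$, and the connecting
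maps
\[\beta,\beta':H^1(C/\pi)\longrightarrow H^2(C/\varpi)\]
for lifting modulo $\pi\varpi$ satisfy $\beta'(x)=\beta(x)+h\cup\bar x$. Here $\bar x$
is the global cocycle of $x$ modulo $\varpi$. The cocycle $h\cup\bar x$ has compact
support, because $h$ vanishes on the decomposition groups at $S$.

Let $P$ and $N_0$ be the image and the kernel of $H^1(C/\pi)\to H^1(C/\varpi)$. Put
$P'=H^2(C/\varpi)/\beta(N_0)$. These spaces are the same for $C$ and $C'$. The Smith
normal form shows that $\dim P=\dim P'$ is the number of elementary divisors divisible by
$\pi$. It also shows that $\pi$ kills $H^2(C')$ exactly when $\beta':P\to P'$ is
bijective.

By \eqref{injsurj} and Poitou--Tate duality, $P$ is a subspace of $H^1(G_S,W)\otimes\cK$
and the dual $P^*$ of $P'$ is a subspace of $H^1(G_S,W^*)\otimes\cK$. We must make the
form $b+b_h$ on $P\times P^*$ non-degenerate, where $b$ does not depend on $Q'$ or
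$\psi'$, and $b_h(x,y)=\langle h\cup x,y\rangle$. Fix bases of $P$ and $P^*$ represented
by cocycles with values in $W$ and $W^*$.

\emph{Step 2: the polar part of $b_h$.}
Use a $p$-th root of unity in $K$ to identify $\Omega(1)$ with $\Omega$ and to normalize
generators $\tau_\q$ of tame inertia modulo $p$. We claim that for basis cocycles $x,y$,
\begin{equation}\label{polar}
b_h(x,y)\equiv\pm\sum_{\q\in Q'}h(\tau_\q)\,
\frac{\langle x(\Fr_\q),y(\Fr_\q)\rangle}{\gamma_\q-1}\pmod\Omega.
\end{equation}
At $\q$ we have $x=d\xi$, where $\xi=x(\Fr_\q)/(\gamma_\q-1)$. Since
$H^3(G_{S\cup Q'},\Omega(1))=0$, we may write $h\cup x\cup y=d\omega$ with $\omega$
integral. Up to sign,
\[b_h(x,y)=\sum_{v\in S}\op{inv}_v(\omega)+
\sum_{\q\in Q'}\op{inv}_\q(\omega+h\cup\xi\cup y).\]
The first sum lies in $\Omega$. At $\q$, write $x\cup y=d\eta$ with $\eta$ integral and
unramified. Then $\omega+h\cup\eta$ is an integral cocycle. The remaining term is the cup
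product of $h$ with the unramified homomorphism $\xi\cup y-\eta$. Its invariant is
$\pm h(\tau_\q)\bigl(\langle\xi,y(\Fr_\q)\rangle-\eta(\Fr_\q)\bigr)$. This proves
\eqref{polar}.

\emph{Step 3: the available forms.}
Let $K^\sharp$ be obtained from $K'$ by adjoining the $p^k$-th roots of all $S$-units.
The $S$-class group is trivial. So if $\q$ splits in $K^\sharp$, there is a character
$\phi_\q$ of order $p^k$ which is totally ramified at $\q$, unramified elsewhere and
locally trivial on $S$. We shall take
\[Q'=\{\q_1,\q_1^c,\dots,\q_n,\q_n^c\},\qquad
\psi'=\prod_i\phi_{\q_i}/\phi_{\q_i}^c,\]
normalized so that $h(\tau_{\q_i})=1=-h(\tau_{\q_i^c})$. Then \eqref{polar} becomes
$b_h\equiv\pm\sum_i\mathsf B(\Fr_{\q_i})/(\gamma_{\q_i}-1)$, where
\[\mathsf B(g)(x,y)=\langle x(g),y(g)\rangle-\langle x(g^c),y(g^c)\rangle,
\qquad g^c=cgc^{-1}.\]

Let $N\subset G_S$ be the subgroup acting trivially on $L$, $K^\sharp$, $\psi_0$ and
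$A[\p^2]$. As $\Gamma$ is perfect, some $g_0$ acts trivially on the first three and as
$1+\varpi_0\op{diag}(1,-1)$ on the last. We claim that the forms $\mathsf B(g)$, for
$g\in g_0N$, span all bilinear forms on $P\times P^*$.

A central element of $G_S/N$ acts on $W$ and $W^*$ by non-trivial scalars. So
restriction to $N$ is injective on $P$ and $P^*$. Over $\cK$, the representations $W$,
$W^*$ and their $c$-conjugates are absolutely irreducible. They are pairwise
non-isomorphic, since their determinants are the four characters
$\psi_0^{\pm2}\langle\cdot\rangle^{\pm2}$. Hence the image of the equivariant map
\[g\longmapsto\bigl(x(g),\,y(g),\,x(g^c),\,y(g^c)\bigr)\qquad(g\in N),\]
where $x$ and $y$ run through the bases, spans its whole target over $\cK$. Now
\[\mathsf B(g_0gg')-\mathsf B(g_0g)-\mathsf B(g_0g')+\mathsf B(g_0)\]
is a $\cK$-bilinear function of the images of $g$ and $g'$. Its values on arbitrary
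vectors of the target include all forms of rank one. The claim follows.

\emph{Step 4: the choice of primes.}
Choose $g_1,\dots,g_n\in g_0N$ such that the forms $\mathsf B_i=\mathsf B(g_i)$ span,
for every given flat. Choose $\gamma\in G_S$ acting trivially on $K^\sharp$, $\psi_0$ and
$A[\p^2]$, with non-trivial image in every $H$. Give $\cK$ the absolute value defined by
the maximal ideal of $\Omega$.

For integers $s_i$, take primes $\q_i$ split over $K$ with Frobenius very close to
$g_i\gamma^{p^{s_i}}$. They are auxiliary and split in $K^\sharp$. In characteristic $p$
we have $x(\gamma^{p^s})=(\gamma-1)^{p^s-1}x(\gamma)$, and similarly for $y$ and for
$\gamma^c$. Therefore
\[\pm(b+b_h)=\sum_iX_i\mathsf B_i+R,\qquad X_i=(\gamma-1)^{-p^{s_i}},\]
where $R$ is bounded independently of the $s_i$.

If $s_1\gg s_2\gg\dots\gg s_n\gg0$, the determinant has absolute value at least $1$.
This follows by induction on $n$. As a polynomial in $X_1$, the determinant has degree at
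most $\op{rank}\mathsf B_1$. The coefficient in that degree is a non-zero constant times
the determinant of $\sum_{i\geq2}X_i\mathsf B_i+R$ on the left and right kernels of
$\mathsf B_1$, and on these kernels $\mathsf B_2,\dots,\mathsf B_n$ still span all forms.
One choice of the $s_i$ serves for all the flats.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MW}]
Put $t_j=p^{j-d}/(p-1)$, so that $t_j+3\kappa<t_{j+1}$. For $j=0,\dots,d$ we construct
$S$ and a character $\psi$ of the form in Lemma \ref{psi0}(3) such that
\begin{equation}\label{induct}
\op{ex}_S(\psi\chi)\leq t_j+2\kappa
\end{equation}
outside a finite union of flats of dimension at most $d-j$. For $j=0$ take $S_0$ and
$\psi_0$; the assertion is empty.

Given the data for $j<d$, apply Proposition \ref{step} to the exceptional flats of
positive dimension, with $k=d-j$. Then $v_p(\pi)=t_{j+1}$, and we get the required bound
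on these flats outside smaller ones.

Now let $\chi$ satisfy \eqref{induct}. The exact sequence
\[X_S(\psi\chi)\to X_{S\cup Q'}(\psi\chi)\to\bigoplus_{v\in Q'}H^2(K'_v,T\otimes\psi\chi)\]
and \eqref{euler} give $\op{ex}_{S\cup Q'}(\psi\chi)\leq t_j+3\kappa<v_p(\pi)$. Since
$\psi'\equiv1\pmod\pi$, the modules $X_{S\cup Q'}(\psi\psi'\chi)$ and
$X_{S\cup Q'}(\psi\chi)$ agree modulo $\pi$. They therefore have the same exponent. This
completes the induction.

For $j=d$ we obtain a character $\psi$ with $r(\psi)$ odd and, by \eqref{rankzero}, with
$r(\psi\chi)=0$ for all but finitely many $\chi$. Let $B/K'$ be the twist by $\psi$ of
$\cO_{\mathsf F(\psi)}\otimes_{\cO_{\mathsf F}}A$. Then $B(LK')$ has finite positive
rank. The variety $A$ is isotypic and has non-solvable Galois image, so it has no factor
of CM type. By Zarhin's theorem \cite{Za}, its torsion over the maximal abelian extension
of $K'$ is finite. So $B(LK')$ has finite torsion, say of order $m$. If a layer $F$
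attains the rank, then $mB(LK')\subset B(F)$. Hence $B(LK')$ is finitely generated.
\end{proof}

Only the following consequence is needed below. The use of ratios of local parameters
follows \cite{Po,MRS}.

\begin{corollary}\label{dense}
There is a layer $K_1$ of $L_0/K_0$ with the following property. Every finite extension
$K$ of $K_1$ contains a set $\cD$, diophantine in $L_0K$, whose closure in
$\prod_{v\in\Sigma}K_v$ contains $\prod_{v\in\Sigma}\cO_v$ for every finite set $\Sigma$
of primes.
\end{corollary}

\begin{proof}
Take $B$ as in Theorem \ref{MW}, a layer with $B(L_0)=B(K_1)$, and a point $P$ of
infinite order. A suitable coordinate on $B(L_0)$ gives an infinite diophantine set
$\cD_0\subset K_1$. Let $t_1,\dots,t_g$ be local parameters at the origin. Let
$\cD_1\subset K_1$ be the diophantine set of all ratios $t(P')/t(P'')$ that are defined,
where $P',P''\in B(L_0)$ and $t=\sum a_it_i$ with $a_i\in\cD_0$.

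As $\cD_0^g$ is Zariski dense, we can choose $t$ with $dt(\log_vP)\neq0$ for all
$v\in\Sigma$. Then $t(n\,m!\,P)/t(m!\,P)\to n$ at each $v\in\Sigma$ as $m\to\infty$. So
the closure of $\cD_1$ contains $\Z$. Put $\cD=\sum\omega_j\cD_1$, for an integral basis
$(\omega_j)$ of $K$.
\end{proof}

\section{A diophantine criterion for ramification}\label{s4}

The notation of Section \ref{s3} is no longer in force.

\subsection{Auxiliary data}
Fix a prime $\ell\geq5$ with $\ell\equiv-1\pmod p$. We choose a finite extension $K$ of
$K_1$, a prime $\lambda\mid\ell$ of $K$ and an elliptic curve $E/K$. With $L=L_0K$,
$G=\op{Gal}(L/K)$ and $V=E[\ell]$, we require:
\begin{enumerate}
\item $\mu_\ell\subset K$, and the image of $G_K$ on $V$ is $\op{SL}_2(\F_\ell)$;
\item $E$ is semistable and has a prime of multiplicative reduction;
\item $E$ has good supersingular reduction at $\lambda$, and $V\subset E(K_\lambda)$;
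\item the Frobenius $\Fr_\lambda\in G$ is either trivial or not in $G^p$.
\end{enumerate}
To arrange this, use Hilbert irreducibility to find a curve over $K_1$ with the stated
reduction at two primes and with image containing $\op{SL}_2(\F_\ell)$. Then pass to a
solvable extension with large enough completions, and finally to a layer. The group
$\op{SL}_2(\F_\ell)$ is perfect, so it survives these base changes.

Fix also a finite set $\cR$ of primes of good reduction, not above $p\ell$, which split
completely in $K(V)$. It will be specified in Section \ref{s5}. Let $\pi\in K$ be a
uniformizer at $\lambda$, and put $m=\ell\,v_\lambda(\ell)/(\ell-1)$. A \emph{Kummer
class} over a field $k$ is an element of the kernel of $H^1(k,V)\to H^1(k,E)$.

\begin{lemma}\label{kill}
There is a finite Galois $\ell$-extension $K''/K$ with the following property. For every
layer $F$ and every prime $w$ of $F$ above $\{\lambda\}\cup\cR$, each class in
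$H^1(F_w,V)$ becomes a Kummer class over $F_wK''$.
\end{lemma}

\begin{proof}
Take $K''=K(\mu_{\ell^N},t^{1/\ell})$, where $t$ has valuation $1$ on $\cR$. Classes
above $\cR$ become unramified, hence Kummer.

Above $\lambda$ we check that the argument of Coates and Greenberg \cite{CG} is uniform
in $k=F_w$, which is unramified over $K_\lambda$. A class $c$ cuts out an abelian
extension $k_c/k$ of exponent $\ell$, with upper ramification breaks at most $m$. Put
$k_N=k(\mu_{\ell^N})$. The formula for the different in the upper numbering shows that
the different of $k_ck_N/k_N$ has valuation at most
\[\rho=(m+1)/\#\op{Gal}(k_N/k)^{m}.\]
This number is independent of $k$ and tends to $0$ as $N\to\infty$. So some integer $a$
of $k_ck_N$ has trace to $k_N$ of valuation at most $\rho$.

The group $V$ lies in the formal group. Suppose a cocycle $(c_\sigma)$ of
$\op{Gal}(k_ck_N/k_N)$ in the formal group has valuations at least $s\geq3\rho$. Add to
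it the coboundary of $\sum_\sigma\sigma(a)c_\sigma/\op{Tr}(a)$. The result has valuations
at least $2(s-\rho)\geq4s/3$. For large $N$ we can start this process with $c$. It
converges, so $c$ is a coboundary in $E(k_ck_N)$.
\end{proof}

Choose a quadratic extension $K'/K$ in which one multiplicative prime is inert and the
others split. Since $K$ is totally imaginary, $E/K'$ has root number $-1$. By Theorem
\ref{sha} and \cite[Theorem 1.2]{DD}, the rank of $E(K')$ is odd. Put $J=K'K''$. For a
layer $F$, the extension $FJ/K'$ is Galois of odd degree. So $E(FJ)$ has odd rank, and
\begin{equation}\label{odd}
\dim\op{Sel}_\ell(E/FJ)\ \text{ is odd.}
\end{equation}
A bar denotes the non-trivial automorphism of $FJ/FK''$. Put $V^+=V$, and let $V^-$ be
the twist of $V$ by the character of $K'/K$.

Call a good prime $v\nmid\ell$ of an extension of $K$ \emph{silent} if $\Fr_v$ acts on
$V$ as $-1$. The local $H^1$ is then zero. Call $v$ \emph{unipotent} if $\Fr_v$ acts by a
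non-trivial unipotent matrix. The local $H^1$ is then a plane, and the symmetric Tate
pairing has exactly two isotropic lines. One is $H^1_{\rm ur}$. The other, $H^1_{\rm tr}$,
equals $[f]\otimes V^{\Fr_v}$ for every $f$ of valuation prime to $\ell$, where $[f]$ is
the Kummer character.

\begin{lemma}\label{cheb}
Let $F$ be a layer.
\begin{enumerate}
\item Let $k$ be $F$ or $FK''$, and let $\phi^\pm$ be linear forms on finite subspaces
$X^\pm\subset H^1(k,V^\pm)$. There are infinitely many unipotent primes of $k$, lying
over primes of $K$ split completely in $FJ$, at which the localization maps
$X^\pm\to H^1_{\rm ur}\simeq\F_\ell$ are $\phi^\pm$.
\item Every ray class of $FJ$ contains infinitely many silent primes of degree one.
\end{enumerate}
\end{lemma}

\begin{proof}
Restriction to $FJ(V)$ is injective on $X^\pm$, because a central element acts as $-1$.
The modules $V^\pm$ are absolutely irreducible and non-isomorphic. So evaluation maps
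$G_{FJ(V)}$ onto $\op{Hom}(X^+,V)\oplus\op{Hom}(X^-,V)$. Let $\tau\in G_{FJ}$ be a
non-trivial unipotent on $V$, and apply Chebotarev's theorem to $g\tau$ for a suitable
$g\in G_{FJ(V)}$. This gives (1). Part (2) holds because $FJ(V)$ is linearly disjoint
from every abelian extension of $FJ$.
\end{proof}

Let $S_1$ consist of $\cR$, the primes above $p\ell$, the bad primes and the primes
ramified in $J$. Choose a unipotent prime $\mathfrak s\notin S_1$ split completely in
$J$. By Lemma \ref{cheb}(2), some $t\in J^\times$ is a local $\ell$-th power above $S_1$
and generates the product of one prime above $\mathfrak s$ and one silent prime of degree
one. Put $\varepsilon=t/\bar t$. This element will serve to correct parities. Let $S$ be
the union of $S_1$, $\mathfrak s$ and the prime of $K$ below the silent prime.

We also write $S$ for the set of primes above $S$ in any extension. The extension
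$LJ(V)/K$ is unramified outside $S$. For $z\in(LJ)^\times$, let $\supp z$ be the set of
primes outside $S$ at which the valuation of $z$ is prime to $\ell$. For a class $c$, let
$\ram c$ be the set of primes outside $S$ at which it ramifies. Since $\ell\neq p$, local
triviality and ramification of a class do not depend on the layer over which it is
viewed.

\begin{definition}
Let $F$ be a layer. A class $c\in H^1(F,V)$ is \emph{admissible} if
\begin{enumerate}
\item it is locally trivial above $S\setminus(\{\lambda\}\cup\cR)$, and
\item every $v\in\ram c$ is unipotent, splits completely in $FJ$, and has
$c_v\in H^1_{\rm tr}$.
\end{enumerate}
An element $z\in(FJ)^\times$ is \emph{admissible} if $z\bar z=1$ and $z$ is a local
$\ell$-th power above $S$.
\end{definition}

\begin{lemma}\label{PT}
Let $\Sigma\supset S$ be a finite set of primes of a layer $F$. Let
$x_v\in H^1(F_v,V)$, for $v\in\Sigma$, satisfy $\sum\langle x_v,x_v\rangle=0$. There is a
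class $c\in H^1(F,V)$ with these localizations which ramifies at no more than one prime
$\q\notin\Sigma$. If $\q$ occurs, then it is unipotent, it lies over a prime of $K$ split
completely in $FJ$, and $c_\q\in H^1_{\rm tr}$. Moreover, every
$y\in H^1(G_{F,\Sigma},V)$ with $\sum\langle x_v,y_v\rangle=0$ is trivial at $\q$.
\end{lemma}

\begin{proof}
Put $\phi(y)=\sum\langle x_v,y_v\rangle$. If $\phi=0$, Poitou--Tate duality gives $c$
with no extra prime. Otherwise choose $\q$ at which localization is $\phi$. Some non-zero
$x_\q\in H^1/H^1_{\rm ur}$ satisfies $\langle x_\q,y_\q\rangle=-\phi(y)$ for all $y$.
Duality gives a class $c$ with components $x_v$ and $x_\q$. By reciprocity
$\langle c_\q,c_\q\rangle=0$, so $c_\q\in H^1_{\rm tr}$.
\end{proof}

\begin{corollary}\label{split}
Let $c$ be admissible, and let $P_1,P_2$ be finite sets of primes of $F$ outside $S$. If
$c$ is trivial on $P_1\cap P_2$, then $c=c_1+c_2$ with $c_i$ admissible and trivial on
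$P_i$.
\end{corollary}

\begin{proof}
Take $\Sigma=S\cup\ram c\cup P_1\cup P_2$. Put $x_v=c_v$ on $P_2$ and $x_v=0$ elsewhere.
Each $x_v$ is isotropic, so Lemma \ref{PT} gives a class $c_1$. The class $c$ is trivial
at the extra prime, so $c_2=c-c_1$ is admissible too.
\end{proof}

\subsection{Points on genus one curves}

\begin{proposition}\label{points}
Let $c\in H^1(F,V)$ be non-zero and admissible, and let $z\in(FJ)^\times$ be admissible.
Suppose that $c$ is trivial at the primes below $\supp z$. Then there is an admissible
$y\in(FJ)^\times$ such that
\begin{enumerate}
\item for each $i\in\{0,\dots,\ell-1\}$ there is $j\in\{0,1\}$ for which $c$ becomes a
Kummer class over $FJ((\varepsilon^jyz^i)^{1/\ell})$;
\item $c$ is trivial at the primes below $\supp y$ that are not in $\ram c$.
\end{enumerate}
The valuations of $y$ above $\ram c$ can be prescribed modulo $\ell$, provided that they
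are non-zero and opposite at conjugate primes.
\end{proposition}

\begin{proof}
Let $f\in(FJ)^\times$ satisfy $f\bar f=1$ and not be an $\ell$-th power. Then
$FJ(f^{1/\ell})$ is dihedral over $FK''$. Let $E_f/FJ$ be the kernel of the trace from
the Weil restriction of $E$ along $FJ(f^{1/\ell})/FJ$. It has an action of
$\Z[\zeta_\ell]$, and $E_f[\mathfrak l]=V$ for $\mathfrak l=(1-\zeta_\ell)$.

We use two facts from \cite[Sections 4--6 and Appendix A]{MR1}. The local conditions
defining $\op{Sel}_{\mathfrak l}(E_f)\subset H^1(FJ,V)$ are self-dual. The dimension of
this group is congruent modulo $2$ to the $\Z_\ell[\zeta_\ell]$-corank of
$\op{Sel}_{\ell^\infty}(E_f)$.

Where $f$ is a local $\ell$-th power, the local condition is that of $E$. At a good prime
$v\nmid\ell$ it is $H^1_{\rm ur}$ if $\ell\mid v(f)$, and $[f]\otimes V^{\Fr_v}$
otherwise. In the last case the stated space is the Kummer image of the
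$\mathfrak l$-torsion, because $E_f[\mathfrak l^2]$ is the extension of $V$ by $V$ with
class $[f]$, and it has the right dimension.

Let $Q$ be a finite set of unipotent primes of $FK''$ which split in $FJ$ and avoid $S$
and $\supp z$. At first, $Q$ is the set of primes above $\ram c$. For $i=0,1$ and a
choice of $j_i\in\{0,1\}$, modify the Selmer structure of $E/FJ$ as follows:
\begin{itemize}
\item use $H^1_{\rm tr}$ above $Q$;
\item if $j_i=1$, use $H^1_{\rm tr}$ at the primes above $\mathfrak s$ where
$[\varepsilon]$ ramifies;
\item if $i=1$, use $[z]\otimes V^{\Fr_v}$ on $\supp z$.
\end{itemize}
The resulting Selmer group splits as $Y_i^+\oplus Y_i^-$, where $Y_i^\pm$ is the Selmer
group of a self-dual structure on $V^\pm$ over $FK''$. By Lemma \ref{kill} and the
hypotheses, $Y_i^+$ contains $c$, whose restriction is non-zero.

Every modified prime splits in $FJ/FK''$. By \cite[Theorem 1.4]{MR1}, a modification at
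$v$ changes the parity of both $\dim Y_i^+$ and $\dim Y_i^-$ by $\dim V^{\Fr_v}$. So
their sum is odd, by \eqref{odd}. Changing $j_i$ affects an odd number of unipotent
primes of $FK''$. We choose $j_i$ so that $\dim Y_i^+$ is odd. Then the four spaces
\[Y_0^+/\langle c\rangle,\qquad Y_1^+/\langle c\rangle,\qquad Y_0^-,\qquad Y_1^-\]
have even dimension.

Suppose that we add to $Q$ a prime at which $c$ is trivial. By duality, the Selmer group
relaxed at this prime maps onto an isotropic line. So each of the four dimensions falls
by one if localization is non-zero on the corresponding space, and rises by one
otherwise.

If one of the four spaces is non-zero, Lemma \ref{cheb} gives a prime which lowers its
dimension. All four dimensions are now odd, hence positive. A vector space is not a union
of two proper subspaces, so the lemma gives a second prime which lowers all four.
Together the two primes lower one dimension by two and raise none. Repeating this, we
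reach $Y_i^+=\langle c\rangle$ and $Y_i^-=0$ for $i=0,1$.

By Lemma \ref{cheb}(2) there is an admissible $y=t/\bar t$ with the prescribed valuations
which equals $\varepsilon^{-j_1}$ modulo local $\ell$-th powers on $\supp z$, and whose
support consists of the primes above $Q$ and one pair of silent primes of degree one. It
satisfies (2).

Put $f=\varepsilon^{j_0}y$ if $i=0$, and $f=\varepsilon^{j_1}yz^i$ if $0<i<\ell$. In each
case the structure of $E_f$ is one of the two above, so
$\op{Sel}_{\mathfrak l}(E_f)=\langle c\rangle$. The corank is therefore odd, and $E_f$
has positive rank by Theorem \ref{sha}. Hence $c$ comes from a point of $E_f$, that is,
it vanishes in $H^1(FJ,E_f)$. Over $FJ(f^{1/\ell})$, the variety $E_f$ is the kernel of
the sum $E^\ell\to E$, with $V$ embedded diagonally. Projection to one factor proves (1).
\end{proof}

\subsection{The tests}
We represent a class in $H^1(L,V)$ by the structure constants of a $V$-torsor. The tuples
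that occur form a constructible set. Equality and addition of classes are diophantine,
since each asserts the existence of an equivariant morphism between finite schemes of
fixed degree. In the same way, it is diophantine that $c$ becomes a Kummer class over
$LJ[X]/(X^\ell-y)$, since this asserts the existence of an equivariant morphism from the
torsor to $E$. Local triviality above a fixed prime of $K$ is diophantine by Lemma
\ref{integrality}.

For $c\in H^1(L,V)$ and $y,z\in(LJ)^\times$ we define three diophantine relations.
\begin{itemize}
\item $\op{Kum}(c,y)$: the class $c$ becomes a Kummer class over $LJ(y^{1/\ell})$ or over
$LJ((\varepsilon y)^{1/\ell})$.
\item $\op{Unr}(c,z)$: there is $y$ such that $\op{Kum}(c,yz^i)$ holds for $0\leq i<\ell$.
\item $\op{In}(c,z)$: there are $y$ and a decomposition $c=c_1+c_2$ such that
$\op{Kum}(c,y)$, $\op{Unr}(c_1,y)$ and $\op{Unr}(c_2,y/z)$ hold.
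\end{itemize}
For $z_1,z_2\in K'^\times$ we define a fourth.
\begin{itemize}
\item $\op{Van}(c,z_1,z_2)$: there is a decomposition $c=c_1+c_2$ such that, for $i=1,2$,
$\op{Unr}(c_i,z_i)$ holds and $c_i\cup[z_i]=0$ in $H^2(LK',V)$.
\end{itemize}
The vanishing of $c_i\cup[z_i]$ is diophantine in $(c_i,z_i)$. It says that the torsor
lifts to the extension of $V$ by $V$ with class $[z_i]$, and this finite group scheme
depends algebraically on $z_i$.

For $z\in K'^\times$ with $z\bar z=1$, we regard $\supp z$ as a set of primes of $K$.

\begin{lemma}\label{tests}
Let $z,z_1,z_2\in K'^\times$ have norm $1$ to $K$.
\begin{enumerate}
\item If $\op{In}(c,z)$ holds, then $\ram c$ lies above $\supp z$.
\item If $\op{Van}(c,z_1,z_2)$ holds, then $c$ is trivial at all primes above
$\supp z_1\cap\supp z_2$.
\end{enumerate}
Both converses hold if $c$ is admissible and $z,z_1,z_2$ are local $\ell$-th powers in
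$K'$ above $S$.
\end{lemma}

\begin{proof}
Kummer classes are unramified outside $S$. So $\op{Kum}(c,y)$ implies
$\ram c\subset\supp y$, as sets of primes of $LJ$. At a prime of $\supp z$, some $yz^i$
has valuation divisible by $\ell$. So $\op{Unr}(c,z)$ implies that $c$ is unramified on
$\supp z$.

For (1), consider a prime where $c$ ramifies. It lies in $\supp y$, so $c_1$ is
unramified there and $c_2$ is ramified. Hence it is not in $\supp(y/z)$, and so it lies
in $\supp z$.

For (2), let $v$ lie above $\supp z_i$. The class $c_i$ is unramified at $v$, so it is an
element of $V/(\Fr_v-1)V$. This group is also the local $H^2$, and the cup product with
$[z_i]$ is multiplication by $\pm v(z_i)$. Thus $c_i$ is trivial at $v$.

For the converses we may assume $c\neq0$. Proposition \ref{points} shows that
$\op{Unr}(c',z')$ holds whenever $c'$ and $z'$ are admissible and $c'$ is trivial below
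$\supp z'$.

In case (1), apply Proposition \ref{points} to $c$ and the element $1$. We get $y$ with
$\op{Kum}(c,y)$, having the same valuations modulo $\ell$ as $z$ above $\ram c$. Then $c$
is trivial at every prime lying below both $\supp y$ and $\supp(y/z)$. Corollary
\ref{split} gives the decomposition.

In case (2), Corollary \ref{split} gives admissible classes $c_i$ trivial above
$\supp z_i$. The class $c_i\cup[z_i]$ is then locally zero everywhere. This is clear
outside $\ram c_i$. At $v\in\ram c_i$ it holds because $c_i$ comes from $V^{\Fr_v}$,
which maps to zero in $V/(\Fr_v-1)V$. Finally, a locally trivial class in $H^2(FK',V)$
is zero. Indeed, the group of such classes is dual to the group of locally trivial
classes in $H^1(FK',V)$, which lies in $H^1(\op{SL}_2(\F_\ell),V)=0$.
\end{proof}

\subsection{Reciprocity}
Put $\cA=\cO_{L,\lambda}/\pi\cO_{L,\lambda}$. It is the union of the corresponding rings
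$\cA_F$ of the layers. A relation on $\cA$ is \emph{diophantine} if its preimage in
$\cO_{L,\lambda}$ is.

For $w\mid\lambda$, the Steinberg relation shows that the Hilbert symbol
$(1+\pi x,1+\pi^{m-1}y)_w$ is the value at $xy$ of a non-zero $\F_\ell$-linear form on
the residue field (cf.\ \cite[Sections 4--5]{BK}). Hence
\[\beta_F(x,y)=\sum_{w\mid\lambda}(1+\pi x,\,1+\pi^{m-1}y)_w\in\F_\ell\]
is a perfect $G$-invariant bilinear pairing on $\cA_F$. Enlarging $F$ multiplies it by a
power of $p$. This affects none of the statements below, so we write $\beta$.

\begin{proposition}\label{orth}
There are diophantine relations $\op{Orth}_\emptyset$ and $\op{Orth}_r$, for $r\in\cR$,
on $\cA\times\cA$ with the following properties. Let $D_r\subset G$ be the decomposition
group of $r$.
\begin{enumerate}
\item $\op{Orth}_\emptyset(x,y)$ holds if and only if $\beta(x,\sigma y)=0$ for all
$\sigma\in G$.
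\item If $\op{Orth}_r(x,y)$ holds, then $\sigma\mapsto\beta(x,\sigma y)$ is constant on
the cosets of $D_r$.
\item If $x$ and $y$ are fixed by $D_r$, then $\op{Orth}_r(x,y)$ holds.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a basis of $V$ and a prime of $K(V)$ above $\lambda$. They identify $H^1(F_w,V)$ with
$(F_w^\times/F_w^{\times\ell})^2$ for all $w\mid\lambda$, compatibly with $G$. The
classes $(a,1)$ and $(1,b)$ are isotropic, and their pairing is the Hilbert symbol up to
a fixed non-zero factor. Let $\cD\subset K'$ be as in Corollary \ref{dense}.

We declare that $\op{Orth}_r(x,y)$ holds if there are lifts of $x$ and $y$, classes
$u,u'\in H^1(L,V)$, and elements $z_1,\dots,z_4$ of the form $t/\bar t$ with
$0\neq t\in\cD$, such that
\begin{itemize}
\item $u=(1+\pi x,1)$ and $u'=(1,1+\pi^{m-1}y)$ at all primes above $\lambda$;
\item $u$ and $u'$ are locally trivial above $S\setminus\{\lambda,r\}$;
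\item $\op{In}(u,z_1)$, $\op{In}(u,z_2)$ and $\op{Van}(u',z_1,z_2)$ hold;
\item $\op{In}(u',z_3)$, $\op{In}(u',z_4)$ and $\op{Van}(u,z_3,z_4)$ hold.
\end{itemize}
For $\op{Orth}_\emptyset$, omit $r$. The first condition is diophantine by Lemma
\ref{integrality} applied to $K(V)$.

Suppose that these conditions hold, and let $\sigma\in G$. By Lemma \ref{tests}, if $u$
ramifies at a prime outside $S$, then $u'$ is trivial at all conjugates of that prime.
The same holds with $u$ and $u'$ exchanged. So $u$ and $\sigma u'$ pair to zero at every
prime outside $S$. By reciprocity, $\beta(x,\sigma y)$ is a fixed multiple of
$\sum_{w\mid r}\langle u,\sigma u'\rangle_w$. This sum is empty for
$\op{Orth}_\emptyset$. Otherwise, $D_r$ fixes each $w\mid r$ and acts trivially on
$H^1(F_w,V)=H^1(K_r,V)$. This proves (2) and one direction of (1).

For (3), lift $x$ and $y$ to a layer $F$ fixed by $D_r$, so that $r$ splits completely in
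$F$. Choose isotropic $a,b\in H^1(K_r,V)$ with $\langle a,b\rangle=1$. Lemma \ref{PT}
gives an admissible class $u$ with the required components above $S\setminus\{r\}$, equal
to $a$ at one prime above $r$ and to $0$ at the others. Outside $S$ it ramifies at most
at one prime $\q$.

Prescribe $u'$ as required above $S\setminus\{r\}$, and to be zero at all conjugates of
$\q$. Above $r$, prescribe the multiples of $b$ for which
\[\sum_{w\in S}\langle\sigma u,u'\rangle_w=0\qquad\text{for all }\sigma\in\op{Gal}(F/K).\]
Each of these equations determines one multiple. Lemma \ref{PT} gives an admissible class
$u'$, ramified outside $S$ at most at one prime $\q'$, and every $\sigma u$ is trivial at
$\q'$. Thus $u$ is trivial at all conjugates of $\q'$. In case (1) the displayed
equations hold by hypothesis, and the same construction applies without $r$.

Let $q$ be the prime of $K$ below $\q$. It splits in $K'$. By Corollary \ref{dense}, we
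can choose $z_1$ close to $1$ above $S$ with $q\in\supp z_1$. Choose $z_2$ in the same
way, and also a unit above the other primes of $\supp z_1$. Then
$\supp z_1\cap\supp z_2=\{q\}$. If $\q$ does not occur, make this intersection empty.
Choose $z_3$ and $z_4$ likewise for $\q'$. Lemma \ref{tests} gives the remaining
conditions.
\end{proof}

\section{Proof of the main theorem}\label{s5}

\subsection{Invariants}
Let $k_\lambda$ be the residue field of $\lambda$. From now on $q=\ell^f$ is its order.

\begin{lemma}\label{invariants}
For $r\in\cR$, the subring $\cA^{D_r}$ is diophantine.
\end{lemma}

\begin{proof}
We claim that $x\in\cA^{D_r}$ if and only if $\op{Orth}_r(ax^{\ell^j},x)$ holds for all
$a\in k_\lambda$ and $0\leq j<f$. One direction is Proposition \ref{orth}(3).

For the other, let $x\in\cA_F$. The ring $\cA_F$ is free of rank one over
$k_\lambda[\op{Gal}(F/K)]$. Decompose
$\cA_F\otimes_{\F_\ell}\bar\F_\ell=\bigoplus\cA_\chi$ according to the characters of
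$\op{Gal}(F/K)$. Each $\cA_\chi$ is a sum of $f$ lines on which $k_\lambda$ acts through
its distinct embeddings. The $\ell$-th power map of $\cA_F$ permutes these lines
cyclically. So if $x_\chi\neq0$, the $\chi$-components of the elements $ax^{\ell^j}$ span
$\cA_\chi$.

Since $x$ is rational over $\F_\ell$, the set of $\chi$ with $x_\chi\neq0$ is stable
under $\chi\mapsto\chi^\ell$. It is therefore stable under inversion, because
$\ell^{p^{n-1}}\equiv-1\pmod{p^n}$.

Now suppose that $x_\chi\neq0$. The pairing $\beta$ between $\cA_{\chi^{-1}}$ and
$\cA_\chi$ is perfect. So for some $x'=ax^{\ell^j}$, the function
$\sigma\mapsto\beta(x',\sigma x)$ has a non-zero Fourier coefficient at $\chi$. By
Proposition \ref{orth}(2), $\chi$ is trivial on $D_r$. Hence $D_r$ fixes $x$.
\end{proof}

\begin{lemma}\label{nonzero}
There is a diophantine set $\cN\subset\cA\setminus\{0\}$ which contains the primitive
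idempotents of every $\cA_F$.
\end{lemma}

\begin{proof}
Choose $y_0\in k_\lambda$ with $\beta(1,y_0)\neq0$. Let $\cN$ consist of those $e$ for
which $\op{Orth}_\emptyset(1-ne,y_0)$ holds for some $n\in\F_\ell$. Then $0\notin\cN$. For
a primitive idempotent, take $n$ to be the number of its conjugates.
\end{proof}

\subsection{Translations}
Fix a prime of $L$ above $\lambda$, and send $x\in\cA$ to the function whose value at $g$
is the residue of $g(x)$. This identifies $\cA$ with the ring of locally constant
functions $\phi:G\to\bar\F_\ell$ satisfying $\phi(\Fr_\lambda g)=\phi(g)^q$. We speak of
the \emph{split case} if $\Fr_\lambda=1$, and of the \emph{non-split case} if
$\Fr_\lambda\notin G^p$.

We now use $d\geq2$ to specify $\cR$. The fields $L$ and $K(V)$ are linearly disjoint over
$K$. So we can take $\cR=\{r_0,\dots,r_d\}$ with Frobenius elements $\gamma_i\in G$ such
that $\gamma_1,\dots,\gamma_d$ is a basis and $\gamma_0\equiv\gamma_1\gamma_2$ modulo
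$G^p$. In the non-split case we also require $\gamma_1\gamma_2\equiv\Fr_\lambda$ modulo
$G^p$.

Put $\gamma=\gamma_0$ in the split case and $\gamma=\Fr_\lambda$ otherwise. On the
quotient of $G$ by the closed subgroup generated by $\gamma_3,\dots,\gamma_d$, choose
coordinates $(s,t)\in\Z_p^2$ with
\[s(\gamma_1)=0,\qquad t(\gamma_2)=0,\qquad s(\gamma)=t(\gamma)=1.\]
Let $\cA_s$ and $\cA_t$ be the subrings of $\cA$ consisting of functions of $s$ alone and
of $t$ alone. Let $\cB\subset\cA$ be the set of all locally constant $\{0,1\}$-valued
functions of $s-t$. These three sets are diophantine by Lemma \ref{invariants}. For $\cB$
in the non-split case, note that every idempotent is fixed by $\Fr_\lambda$.

Two tuples of functions on $\Z_p$ are \emph{translates} if a single $j\in\Z_p$ satisfies
$a_i'(x)=a_i(x+j)$ for all $i$ and $x$.

\begin{proposition}\label{translate}
There is a diophantine set $\cC\subset\cA$, identified with the Boolean algebra of locally
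constant functions $\Z_p\to\{0,1\}$, with the following properties.
\begin{enumerate}
\item The indicator function of each coset $j+p^N\Z_p$ lies in $\cN$.
\item The relation of being translates is diophantine on $\cC^n\times\cC^n$, by a system
of equations computable from $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
First consider tuples $(a_i)$ and $(a_i')$ in $\cA_s$. We claim that they are translates
if and only if there are $b_i\in\cA_t$ and $e,e'\in\cB\cap\cN$ with
\[e\,(a_i-b_i)=0=e'\,(a_i'-b_i)\qquad\text{for all }i.\]
If $e(j)=1=e'(j')$, these equations give $a_i(t+j)=b_i(t)=a_i'(t+j')$. Conversely, suppose
$a_i'(s)=a_i(s+j)$, and let $p^N$ be a common period. Take $b_i(t)=a_i(t)$, and let $e$
and $e'$ be the indicators of $p^N\Z_p$ and $-j+p^N\Z_p$. These are primitive idempotents
for a layer in which $\lambda$ splits completely. This proves the claim.

In the split case, let $\cC$ be the set of idempotents of $\cA_s$. Both assertions follow.

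In the non-split case, let $\cC=\cB$. We code its elements by quadratic residue symbols.
Fix a non-square $\nu\in k_\lambda$. Say that $(a,b)\in\cA_s\times\cA_t$ \emph{codes}
$e\in\cB$ if
\[a+b=(1+(\nu-1)e)\,y^2\qquad\text{for some }y\in\cA^\times.\]
All residue degrees are odd. So this says that $a(s)+b(t)$ never vanishes, and that it is
a non-square exactly when $e(s-t)=1$.

We claim that $(e_i)$ and $(e_i')$ are translates if and only if there are translates
$a,a'\in\cA_s$ and elements $b_i\in\cA_t$ such that $(a,b_i)$ codes $e_i$ and $(a',b_i)$
codes $e_i'$. Translating $a$ translates the coded function by the same amount. So it only
remains to code the given $e_i$ with a common $a$.

Let $M=p^N$ be a large common period, and let $\alpha$ generate $\F_{q^M}$ over $\F_q$.
Prescribe the quadratic characters of the $M$ elements $\alpha^{q^j}+\theta$, for $j$
modulo $M$. By Weil's bound, at least $2^{-M}q^M-Mq^{M/2}-M$ elements
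$\theta\in\F_{q^M}$ give the prescribed values. This number is positive for large $M$,
since $q\geq5$. Choose $\theta_i$ giving the pattern $e_i$, and put $a(s)=\alpha^{q^s}$
and $b_i(t)=\theta_i^{q^t}$.
\end{proof}

\subsection{Turing machines}
The last step is a variant of the finite tiling problem (cf.\ Kari \cite{Ka}).

\begin{proof}[Proof of Theorem \ref{main}]
Consider a Turing machine started at the left end of an empty one-way tape. We may assume
that it never leaves the tape and that it stays in place once it has halted.

Colour each cell of $\Z^2$ either as \emph{outside}, or as \emph{inside} with a tape letter
and possibly the head in some state. Impose the following rules. Each can be checked in a
$3\times3$ window.
\begin{enumerate}
\item No $2\times2$ square contains exactly three inside cells.
\item An inside cell above an outside cell carries the blank letter. It carries the head,
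in the initial state, if its left neighbour is outside, and otherwise it carries no head.
\item An inside cell above an inside cell is obtained from the three cells below it by one
step of the machine. The head may not move onto an outside cell.
\item A head below an outside cell is in the halting state.
\end{enumerate}
A \emph{corner} is an inside cell whose left and lower neighbours are outside. By rule (1),
the connected components of the set of inside cells are products of intervals.

We claim that the machine halts if and only if there are a locally constant colouring $c$
of $\Z_p$ and elements $i,j\in\Z_p$ such that the colouring
\[(a,b)\longmapsto c(x+ai+bj)\]
obeys the rules for every $x\in\Z_p$ and has a corner for some $x$.

Such a colouring of $\Z^2$ is periodic in both directions. So the outside neighbours of a
corner recur to its right and above it, and its component is a finite rectangle. The rows
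of this rectangle are successive configurations of the machine, and the last is a halting
one.

Conversely, a halting computation fills a rectangle, of width $w$ and height $h$ say. Take
$i=1$, $j=w+3$ and $p^N>j(h+4)$. Put the cell $(a,b)$ of the rectangle at $a+bj$ modulo
$p^N$, and colour all other residues as outside. Each resulting colouring of $\Z^2$
consists of copies of the rectangle, no two of which meet the same window. This proves the
claim.

A locally constant colouring of $\Z_p$ is a tuple of orthogonal elements of $\cC$ with sum
$1$. Introduce nine colourings $c_{a,b}$, for $0\leq a,b\leq2$, as unknowns. Require the
tuple $(c_{a+1,b})_{a\leq1}$ to be a translate of $(c_{a,b})_{a\leq1}$, and the tuple
$(c_{a,b+1})_{b\leq1}$ to be a translate of $(c_{a,b})_{b\leq1}$. This says that
$c_{a,b}(x)=c_{0,0}(x+ai+bj)$ for some $i$ and $j$.

A window is forbidden by setting a product of nine idempotents equal to zero. Let
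$\iota\in\cC$ be the indicator of the windows with a corner at their centre; it is a
polynomial in the unknowns. A corner exists if and only if $e\iota=e$ for some
$e\in\cC\cap\cN$.

By Proposition \ref{translate}, these conditions form a system of equations over $L_0$. It
is assembled effectively from copies of finitely many fixed systems, whose coefficients lie
in one number field. Lemma \ref{constants} converts it into a system over $\Z$, which is
solvable in $L_0$ exactly when the machine halts.
\end{proof}

\section{Explicit examples}\label{s6}

\begin{proof}[Proof of Corollary \ref{examples}]
Let $K$ have $r_2\geq1$ complex places. By class field theory, the compositum of its
$\Z_p$-extensions has Galois group $\Z_p^d$ with $d\geq r_2+1\geq2$. This gives (1).

Let $E/K$ have complex multiplication by an order $R$. Then $\op{Gal}(K(E[p^\infty])/K)$
has an open subgroup which is also open in $(R\otimes\Z_p)^\times$. So $K(E[p^\infty])$ is
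a $\Z_p^2$-extension of a number field, and (2) follows.
\end{proof}

For instance, let $E$ be the curve $y^2=x^3-x$. No algorithm decides whether a system of
polynomial equations over $\Z$ has a solution in $\Q(i,E[3^\infty])$, and the same is true
for the $\Z_3^2$-extension of $\Q(i)$.

\begin{thebibliography}{ABHS}

\bibitem[ABHS]{ABHS} L.~Alp\"oge, M.~Bhargava, W.~Ho and A.~Shnidman, Rank stability in
quadratic extensions and Hilbert's tenth problem for the ring of integers of a number
field, arXiv:2501.18774.

\bibitem[BB1]{BB1} M.~Bhargava and A.~Burungale, A Diophantine definition of $\Z$ in $\Q$,
arXiv:2611.16130.

\bibitem[BB2]{BB2} M.~Bhargava and A.~Burungale, Hilbert's tenth problem over number
fields, arXiv:2612.08971.

\bibitem[BK]{BK} S.~Bloch and K.~Kato, $p$-adic \'etale cohomology, \emph{Publ. Math.
IH\'ES} 63 (1986), 107--152.

\bibitem[CG]{CG} J.~Coates and R.~Greenberg, Kummer theory for abelian varieties over local
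fields, \emph{Invent. Math.} 124 (1996), 129--174.

\bibitem[\c CW]{CW} M.~\c Ciperiani and A.~Wiles, Solvable points on genus one curves,
\emph{Duke Math. J.} 142 (2008), 381--464.

\bibitem[DD]{DD} T.~Dokchitser and V.~Dokchitser, Root numbers and parity of ranks of
elliptic curves, \emph{J. Reine Angew. Math.} 658 (2011), 39--64.

\bibitem[FHV]{FHV} M.~Fried, D.~Haran and H.~V\"olklein, Real Hilbertianity and the field
of totally real numbers, \emph{Contemp. Math.} 174 (1994), 1--34.

\bibitem[Ge]{Ge} T.~Gehrunger, The parity conjecture for semistable genus-$2$ Jacobians,
arXiv:2612.48326.

\bibitem[GV]{GV} R.~Greenberg and V.~Vatsal, On the Iwasawa invariants of elliptic curves,
\emph{Invent. Math.} 142 (2000), 17--63.

\bibitem[Ka]{Ka} J.~Kari, Reversibility and surjectivity problems of cellular automata,
\emph{J. Comput. System Sci.} 48 (1994), 149--182.

\bibitem[KP]{KP} P.~Koymans and C.~Pagano, Hilbert's tenth problem via additive
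combinatorics, arXiv:2412.01768.

\bibitem[Li]{Lim} M.~F.~Lim, On Iwasawa theory of abelian varieties over
$\Z_p^2$-extension with applications to Diophantine stability and integrally Diophantine
extensions, arXiv:2604.05739.

\bibitem[Ma]{Ma} Yu.~Matiyasevich, The Diophantineness of enumerable sets, \emph{Dokl.
Akad. Nauk SSSR} 191 (1970), 279--282.

\bibitem[MR1]{MR1} B.~Mazur and K.~Rubin, Finding large Selmer rank via an arithmetic
theory of local constants, \emph{Ann. of Math.} 166 (2007), 579--612.

\bibitem[MR2]{MR2} B.~Mazur and K.~Rubin, Ranks of twists of elliptic curves and Hilbert's
tenth problem, \emph{Invent. Math.} 181 (2010), 541--575.

\bibitem[MRS]{MRS} B.~Mazur, K.~Rubin and A.~Shlapentokh, Existential definability and
diophantine stability, \emph{J. Number Theory} 254 (2024), 1--64.

\bibitem[MT]{MT} B.~Mazur and J.~Tate, Refined conjectures of the ``Birch and
Swinnerton-Dyer type'', \emph{Duke Math. J.} 54 (1987), 711--750.

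\bibitem[Mo]{Mo} P.~Monsky, On $p$-adic power series, \emph{Math. Ann.} 255 (1981),
217--227.

\bibitem[MB]{MB} L.~Moret-Bailly, Groupes de Picard et probl\`emes de Skolem II,
\emph{Ann. Sci. \'Ecole Norm. Sup.} 22 (1989), 181--194.

\bibitem[Ne1]{Ne1} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem[Ne2]{Ne2} J.~Nekov\'a\v r, Compatibility of arithmetic and algebraic local
constants (the case $\ell\neq p$), \emph{Compos. Math.} 151 (2015), 1626--1646.

\bibitem[OA1]{OA1} OpenAI, Hilbert's tenth problem over the rational numbers, preprint
(2026), github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, preprint on the finiteness of Tate--Shafarevich groups (2026),
Theorem 1.1; reference 22 of \cite{Ge}.

\bibitem[Pa]{Pa} J.~Park, A universal first-order formula defining the ring of integers in
a number field, \emph{Math. Res. Lett.} 20 (2013), 961--980.

\bibitem[Po]{Po} B.~Poonen, Using elliptic curves of rank one towards the undecidability of
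Hilbert's tenth problem over rings of algebraic integers, in \emph{Algorithmic number
theory (Sydney, 2002)}, Springer, 2002, 33--42.

\bibitem[RW]{RW} A.~Ray and T.~Weston, Hilbert's tenth problem in anticyclotomic towers of
number fields, arXiv:2302.04157.

\bibitem[Sh]{Sh} A.~Shlapentokh, Rings of algebraic numbers in infinite extensions of $\Q$
and elliptic curves retaining their rank, arXiv:0705.4324.

\bibitem[SD]{SD} P.~Swinnerton-Dyer, The solubility of diagonal cubic surfaces, \emph{Ann.
Sci. \'Ecole Norm. Sup.} 34 (2001), 891--912.

\bibitem[Za]{Za} Yu.~Zarhin, Endomorphisms and torsion of abelian varieties, \emph{Duke
Math. J.} 54 (1987), 131--145.

\end{thebibliography}
\end{document}
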